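\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\defi}[1]{\textbf{#1}}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\GW}{\mathrm{GW}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{Question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Rational connectedness and Fano towers]{The symplectic invariance of rational connectedness for Fano towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Koll\'ar conjectured that rational connectedness is invariant under symplectic deformation equivalence. We prove this in every dimension when one of the two manifolds is Fano, and more generally when it is an iterated smooth fibration with Fano fibers. We also show that the Fujita invariant of an arbitrary polarized manifold is a symplectic invariant.
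\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A theorem of Koll\'ar~\cite{Kol98} and Ruan~\cite{Rua99} says that a projective manifold is covered by rational curves if and only if it has a nonzero genus zero Gromov--Witten invariant with a point insertion. Two K\"ahler manifolds are \defi{symplectic deformation equivalent} if, after a diffeomorphism, their K\"ahler forms are joined by a path of symplectic forms. Uniruledness is therefore preserved by this relation, which suggests the following.

\begin{conjecture}[{\cite[Conjecture~4.2.7]{Kol98}}]\label{conj}
A projective manifold which is symplectic deformation equivalent to a rationally connected one is rationally connected.
\end{conjecture}

The difficulty is that rational curves through two general points need not give a nonzero invariant. They may degenerate to chains containing obstructed curves, whose contribution has no evident sign.

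There are two known ways around this. One is to compute an invariant with two point insertions, which is possible for explicit manifolds such as homogeneous spaces. The other is to use birational geometry in low dimensions. In this way Voisin~\cite{Voi08} proved the conjecture for Fano threefolds and for threefolds with $b_2\le2$. Tian proved it for all threefolds~\cite{Tia12} and for Fano fourfolds of pseudo-index at least two~\cite{Tia15}. To our knowledge, it was open for Fano manifolds in each dimension greater than three.

A \defi{Fano tower} is a sequence
\begin{equation}\label{eq:tower}
X_m\longrightarrow X_{m-1}\longrightarrow\cdots\longrightarrow X_1\longrightarrow X_0=\{\text{a point}\}
\end{equation}
of smooth morphisms of projective manifolds whose fibers are Fano manifolds. The manifold $X_m$ is rationally connected, but it is usually not Fano when $m\geq2$. Our main result is as follows.

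\begin{theorem}\label{thm:main}
Let $X$ be a Fano manifold or, more generally, the top stage of a Fano tower. Then every compact K\"ahler manifold which is symplectic deformation equivalent to $X$ is projective and rationally connected.
\end{theorem}

The method also gives a quantitative form of the theorem of Koll\'ar and Ruan, with no positivity assumption. For an ample line bundle $H$ on a projective manifold $X$, the \defi{Fujita invariant} is
\[
a(X,H):=\inf\{t>0\mid K_X+tH\text{ is pseudo-effective}\}.
\]
By \cite{BDPP13} it is positive exactly when $X$ is uniruled. For $A\in H_2(X;\Z)$, write $c_1(A)=-K_X\cdot A$. When $c_1(A)\geq1$, put
\begin{equation}\label{eq:N}
N(A):=\int_{[\Mb_{0,2}(X,A)]^{vir}}ev_1^*[pt]\cup\psi_1^{\,c_1(A)-1},
\end{equation}
where $\psi_1$ is the cotangent line class at the first marked point.

\begin{theorem}\label{thm:fujita}
For every projective manifold $X$ and ample line bundle $H$,
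\[
a(X,H)=\sup\left\{\frac{c_1(A)}{H\cdot A}\;\middle|\;N(A)\ne0\right\},
\]
where $\sup\emptyset=0$. Consequently, $a(X,H)$ depends only on the symplectomorphism type of $(X,\omega)$, where $\omega$ is a K\"ahler form in the class $c_1(H)$.
\end{theorem}

We do not prove Conjecture~\ref{conj} in general, and we do not produce an invariant with two point insertions. Instead we show that $H_2(X;\Q)$ is spanned by classes detected by invariants with one point insertion. By Proposition~\ref{prop:obstruction}, this is enough.

The use of Seidel elements on a tower comes from the work of Hwang, Lee and Suh~\cite{HLS} on the Gromov width of generalized Bott manifolds. These are towers of projective bundles, and they need not be Fano. The required invariant is not computed there. It is forced to be nonzero because Seidel elements are units in quantum cohomology, and the unknown correction terms are controlled by their area. We use the first idea, and the second has an analogue here. In Proposition~\ref{prop:positive}, a minimality condition on the class removes the corrections coming from reducible curves. In Proposition~\ref{prop:lift}, the invertibility of Seidel elements carries the resulting invariants up the tower. Theorem~\ref{thm:fujita} follows by combining Proposition~\ref{prop:positive} with the bend-and-break estimate in Proposition~\ref{prop:bend}.

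Several ingredients have precedents. The passage from stable maps to polynomials is Givental's~\cite{Giv96}, and Braverman~\cite{Bra04} interpreted point descendants of flag manifolds through spaces of based quasi-maps. As far as we recall, positivity of point descendants on Fano manifolds also underlies the recent proof of the generalized Mukai conjecture~\cite{OAI26}. We claim no novelty for that case of Proposition~\ref{prop:positive}. Seidel elements were used to lift invariants from the base of a fibration in \cite{LM03,Hyv12,BPX24}. Proposition~\ref{prop:bend} builds on the method of Mori and Miyaoka~\cite{MM86} and on its sharp form due to Jovanovic, Lehmann and Riedl~\cite{JLR25}.

\section{Fano towers}\label{sec:towers}

Let $X$ be a complex projective manifold of dimension $n$. A rational curve is a nonconstant morphism $f\colon\PP^1\to X$. It is \defi{free} if $f^*TX$ is globally generated, and then its class in $H_2(X;\Z)$ is called a free class. We write $A'<A$ if $A-A'$ is the class of a nonzero effective $1$-cycle. We use the following facts from \cite[II.3, II.7]{Kol96}.
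\begin{enumerate}
\item[(F1)] Fix a polarization and an integer $e$. There is a closed subset $W_e\subsetneq X$ such that every rational curve of degree at most $e$ which is not contained in $W_e$ is free.
\item[(F2)] Let $f$ be free of class $A$. Then $c_1(A)\ge2$, and the deformations of $f$ cover a dense open subset of $X$. The deformations fixing $f(0)$ are unobstructed and have dimension $c_1(A)$.
\item[(F3)] A nonconstant map from a tree of projective lines, each component of which is free or constant, deforms to a free curve.
\end{enumerate}

\begin{definition}
A free class $A$ is \defi{optimal} if $c_1(A')<c_1(A)$ for every free class $A'<A$.
\end{definition}

\begin{example}\label{ex:optimal}
On a Fano manifold all free classes are optimal. On an arbitrary $X$, a class of least degree among the free classes with $c_1\geq d$ is optimal, for any $d$ and any polarization.
\end{example}

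Fano manifolds are rationally connected and simply connected \cite{Cam92,KMM92}. Hence every stage of a Fano tower is simply connected.

\begin{lemma}\label{lem:span}
In a Fano tower~\eqref{eq:tower}, the kernel of $H_2(X_j;\Q)\to H_2(X_{j-1};\Q)$ is spanned by optimal classes of $X_j$.
\end{lemma}

\begin{proof}
Let $B$ be a fiber of $X_j\to X_{j-1}$. By the homotopy exact sequence and the Hurewicz theorem, the kernel is the image of $H_2(B;\Q)$.

Since $B$ is Fano, $h^{2,0}(B)=0$, and the cone theorem shows that $H_2(B;\Q)$ is spanned by rational curves. Let $R$ be one of them. Each point of $R$ is joined to a very general point of $B$ by a free curve \cite[IV.3.9]{Kol96}. If we attach enough of these curves to $R$, then the union of $R$ with some nonempty collection of them is smoothable \cite[II.7.9]{Kol96}. A general smoothing is free by (F1). So $[R]$ is a difference of sums of free classes, and free classes span $H_2(B;\Q)$.

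A free curve in $B$ is free in $X_j$, because $B$ has trivial normal bundle. Let $A$ be its class, and let $A'<A$ be free. The pullback of an ample class from $X_{j-1}$ vanishes on $A$. It therefore vanishes on each component of an effective cycle representing $A-A'$. These components lie in fibers, where $-K_{X_j}$ is ample. Thus $c_1(A-A')>0$.
\end{proof}

\section{Ruling classes}\label{sec:ruling}

In this section we introduce the symplectic invariant used in the proof of Theorem~\ref{thm:main}. Cohomology has rational coefficients unless stated otherwise.

Let $M$ be a closed connected symplectic manifold. For $0\ne A\in H_2(M;\Z)$, define an operator $Q_A$ on $H^*(M)$ by
\[
\int_MQ_A(\alpha)\cup\beta=\GW^M_{A,2}(\alpha,\beta),
\]
where the right hand side is the genus zero Gromov--Witten invariant. These operators are unchanged by deformations of the symplectic form. The invariant vanishes if, for some tame almost complex structure, no stable map of class $A$ joins given cycles dual to $\alpha$ and $\beta$. For projective manifolds it agrees with the algebraic invariant \cite{LT99,Sie99}.

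\begin{definition}
A class $A$ is a \defi{ruling class} if there are nonzero classes $A_1,\dots,A_r$ with sum $A$ and elements $h_1,\dots,h_r\in H^*(M)$ such that
\begin{equation}\label{eq:word}
h_rQ_{A_r}\cdots h_1Q_{A_1}[pt]\ne0.
\end{equation}
Here $r\geq1$ and $h_i$ acts by cup product. We denote the span of the ruling classes by $V(M)\subset H_2(M;\Q)$.
\end{definition}

The subspace $V(M)$ is preserved by symplectic deformation equivalence.

\begin{proposition}\label{prop:obstruction}
Let $Y$ be a compact K\"ahler manifold with $V(Y)=H_2(Y;\Q)$. Then $Y$ is projective and rationally connected.
\end{proposition}

\begin{proof}
We use the rational quotient \cite{Cam92,Cam04,KMM92}. It is a dominant meromorphic map $\rho\colon Y\dashrightarrow Z$ to a compact K\"ahler manifold, which is holomorphic and proper over a dense Zariski open set. A very general fiber $F$ contains every rational curve which meets it. If $Z$ is a point, then $Y$ is projective and rationally connected. Suppose that $\dim Z>0$.

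Let $I\subset H^*(Y)$ be the kernel of restriction to $Y\setminus F$. This is an ideal containing $[pt]$, and its elements are the duals of cycles in $F$. Let $\alpha\in I$. A genus zero stable map which meets $F$ lies in $F$. Hence $Q_A(\alpha)$ vanishes on every cycle in $Y\setminus F$, that is, $Q_A(\alpha)\in I$. For the same reason, $Q_A(\alpha)=0$ unless $A$ comes from $H_2(F;\Z)$. Applying this to the factors of \eqref{eq:word} in turn, we see that $V(Y)$ lies in the image of $H_2(F;\Q)$.

On the other hand, the pullback by $\rho$ of a K\"ahler form on $Z$ is a nonzero closed positive $(1,1)$-current. Its class in $H^2(Y;\mathbb R)$ is nonzero because $Y$ is K\"ahler, and it restricts to zero on $F$. So $H_2(F;\Q)\to H_2(Y;\Q)$ is not onto, which is a contradiction.
\end{proof}

We will find ruling classes by integrating cotangent line classes. Let $g\colon X\to\PP^N$ be a morphism from a projective manifold, and put $L=g^*c_1(\mathcal O(1))$. If $e=L\cdot A>0$, composition with $g$ followed by stabilization gives a morphism $\sigma\colon\Mb_{0,2}(X,A)\to\Mb_{0,2}(\PP^N,e)$. For $k\geq0$, define $J_{A,k}\in H^*(X)$ by
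\begin{equation}\label{eq:J}
\int_XJ_{A,k}\cup\alpha=\int_{[\Mb_{0,2}(X,A)]^{vir}}ev_1^*[pt]\cup ev_2^*\alpha\cup\sigma^*\psi_1^k.
\end{equation}

\begin{lemma}\label{lem:recursion}
We have $J_{A,0}=Q_A[pt]$ and
\begin{equation}\label{eq:recursion}
(L\cdot A)\,J_{A,k+1}=L\cup J_{A,k}+\sum(L\cdot A_2)\,Q_{A_2}J_{A_1,k},
\end{equation}
where the sum is over $A_1+A_2=A$ with $L\cdot A_1>0$ and $L\cdot A_2>0$. In particular, if $J_{A,k}\ne0$, then $A$ is a ruling class.
\end{lemma}

\begin{proof}
Let $h$ be the hyperplane class. By \cite[Theorem~1]{LP04}, the relation
\[
e\,\psi_1=ev_2^*h-ev_1^*h+\sum_{e_1+e_2=e}e_2\,D_{e_1,e_2}
\]
holds on $\Mb_{0,2}(\PP^N,e)$. Here $e_1,e_2>0$, and $D_{e_1,e_2}$ is the divisor of maps with two components of degrees $e_1$ and $e_2$, carrying the first and the second marked point respectively. The pullback of $D_{e_1,e_2}$ is the sum of the virtual boundary divisors indexed by $A_1+A_2=A$ with $L\cdot A_i=e_i$. On each of them, $\sigma^*\psi_1$ is pulled back from the first factor.

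Substitute this relation for one factor $\psi_1$ in the definition of $J_{A,k+1}$. The splitting axiom and $L\cup[pt]=0$ give \eqref{eq:recursion}. By induction, $J_{A,k}$ is a linear combination of expressions of the form \eqref{eq:word} with $\sum A_i=A$.
\end{proof}

\section{Optimal classes}\label{sec:optimal}

In this section we show that $N(A)>0$ for every optimal class $A$. Fix an embedding $X\subset\PP^N$ and a class $A$ of degree $e>0$. Choose $x\in X\setminus W_e$ and a lift $\hat x\in\C^{N+1}$. Let $\Mb_x\subset\Mb_{0,2}(X,A)$ be the fiber of $ev_1$ over $x$.

Consider a point $(C,p_1,p_2,f)$ of $\Mb_x$. Let $C_0$ be the component containing $p_1$, and put $f_0=f|_{C_0}$. Choose a coordinate $w$ on $C_0$ such that $w(p_1)=0$, and $w=\infty$ at $p_2$ or at the node leading to $p_2$. It is unique up to scaling. The rest of $C$ consists of trees $T_1,\dots,T_r$ attached at points $w_1,\dots,w_r\in\C^*$, and possibly one tree attached at $\infty$. By stability each tree has positive degree. Let $e_j$ be the degree of $T_j$, and let $\hat f_0\colon\C\to\C^{N+1}\setminus\{0\}$ be the polynomial lift of $f_0$ with $\hat f_0(0)=\hat x$. We call
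\begin{equation}\label{eq:v}
v(w):=\hat f_0(w)\prod_{j=1}^r(1-w/w_j)^{e_j}=\hat x+a_1w+\dots+a_ew^e
\end{equation}
a \defi{polynomial of the stable map}. Let $\LL$ be the cotangent line bundle at $p_1$.

\begin{lemma}\label{lem:sections}
The coefficient $a_j$ is a section of $\LL^j\otimes\C^{N+1}$ over $\Mb_x$. These sections have no common zero.
\end{lemma}

\begin{proof}
A nonzero vector $\tau\in T_{p_1}C$ fixes $w$ by the condition $dw(\tau)=1$. Then $w$ extends to a map $C\to\PP^1$ of degree one. It varies algebraically in families, being given by the pencil $|\mathcal O_C(p_1)|$. So we obtain a family of maps $(f,w)$ to $\PP^N\times\PP^1$ of bidegree $(e,1)$. Givental's morphism (\cite{Giv96}, \cite[Lemma~2.6]{LLY97}) sends such a map to the polynomial \eqref{eq:v}, up to a scalar which we fix by $v(0)=\hat x$. Replacing $\tau$ by $c\tau$ multiplies $a_j$ by $c^j$, which proves the first claim.

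If all $a_j$ vanish, then $f_0$ is constant and $r=0$. Then $C_0$ has only two special points, which contradicts stability.
\end{proof}

We thus have a morphism $\Phi$ from $\Mb_x$ to a weighted projective space, with $\Phi^*\mathcal O(m)=\LL^m$ for sufficiently divisible $m$. The polynomials \eqref{eq:v} form the affine cone over its image, with the vertex removed.

\begin{lemma}\label{lem:dimension}
The space $\Mb_x$ is a finite union of constructible subsets $\Sigma$, each having a free class $A'\le A$ with the following properties.
\begin{enumerate}
\item The polynomials of the maps in $\Sigma$ form a set of dimension at most $c_1(A')$.
\item Either the inequality in \textup{(1)} is strict, or $A'<A$, or all the maps in $\Sigma$ have irreducible domain.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A_0$ be the class of $f_0$. Since $x\notin W_e$, the map $f_0$ is free or constant. In either case it depends on $c_1(A_0)$ parameters.

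Call $T_j$ \emph{movable} if $f_0(w_j)\notin W_e$, and let $s$ be the number of movable trees. The set $f_0^{-1}(W_e)$ is finite. So for a given $f_0$, the trees which are not movable have only finitely many positions. Each movable tree has a nonconstant component $R_j$ whose image contains $f_0(w_j)$, and $R_j$ is free by (F1). If $A_0=0$, then $r\geq1$ and all $T_j$ are movable. Hence by (F3) the class
\[
A':=A_0+\sum_{T_j\text{ movable}}[R_j]
\]
is free in all cases. We have $A'\le A$, and $c_1(A')\geq c_1(A_0)+2s$ by (F2).

Subdivide $\Mb_x$ according to the dual graph, the classes of the components, and the set of movable trees. The polynomial is determined by $f_0$, the $w_j$ and the $e_j$. So on each piece it depends on at most
\[
c_1(A_0)+s\le c_1(A')-s
\]
parameters. This proves (1), with strict inequality if $s>0$. If $s=0$ and $C$ is reducible, then $A'=A_0<A$.
\end{proof}

\begin{proposition}\label{prop:positive}
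Let $d=c_1(A)\geq1$.
\begin{enumerate}
\item Suppose that $A$ is optimal. For general $x$ and suitable $m>0$, there are $d-1$ sections of $\LL^m$ over $\Mb_x$ whose common zero locus is finite, nonempty, transverse, and consists of free maps with irreducible domain. In particular, $N(A)>0$.
\item If $N(A)\ne0$, then there is a free class $A'\le A$ with $c_1(A')\geq d$.
\end{enumerate}
\end{proposition}

\begin{proof}
The number $N(A)$ is the degree of $c_1(\LL)^{d-1}$ on the virtual class of $\Mb_x$, which has dimension $d-1$. If it is nonzero, then $\Phi(\Mb_x)$ has dimension at least $d-1$. So (2) follows from Lemma~\ref{lem:dimension}.

Suppose that $A$ is optimal. Let $U_x\subset\Mb_x$ be the open substack of maps with irreducible domain. By (F1) and (F2), it is smooth of dimension $d-1$, its virtual class is its fundamental class, and it is nonempty for general $x$. A map in $U_x$ is recovered from its polynomial, so $\Phi(U_x)$ has dimension $d-1$. By Lemma~\ref{lem:dimension} and optimality, $\Phi(\Mb_x\setminus U_x)$ has dimension at most $d-2$.

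Choose $m$ such that $\mathcal O(m)$ is very ample, and pull back $d-1$ general sections. Their common zeros are finite in number, exist, and lie in $U_x$. They are transverse by Bertini's theorem. Each zero contributes a positive rational number to $N(A)$.
\end{proof}

\section{Lifting ruling classes}\label{sec:lift}

The optimal classes of the top stage of a tower do not span its homology in general, see Example~\ref{ex:Hirzebruch}. We obtain the remaining classes from the lower stages, by means of the Seidel representation.

Let $P\to S^2$ be a Hamiltonian fibration with closed fiber $F$. Let $u$ be its coupling class and $c$ its vertical first Chern class. Let $\Lambda$ be the rational Novikov ring in the variables $q$ and $t$, and let $i_!\colon H^*(F)\to H^*(P)$ be the Gysin map.

\begin{theorem}[\cite{Sei97,LMP99,McD00}]\label{thm:seidel}
Define a $\Lambda$-linear endomorphism $\Psi$ of $QH^*(F;\Lambda)$ by
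\[
\int_F\Psi(a)\cup b=\sum_{S}\GW^P_{S,2}(i_!a,i_!b)\,q^{c(S)}t^{u(S)},
\]
where $S$ runs over the section classes of $P$. Then $\Psi$ is quantum multiplication by the Seidel element of $P$. In particular, $\Psi$ is invertible.
\end{theorem}

\begin{proposition}\label{prop:lift}
Let $\pi\colon X\to Y$ be a smooth morphism of projective manifolds with connected fibers, where $Y$ is simply connected. Then every optimal class $B$ of $Y$ is the image of a ruling class of $X$.
\end{proposition}

\begin{proof}
Put $d=c_1(B)$. Embed $Y$ in $\PP^N$, and define the classes $J_{A,k}$ using the composition $X\to Y\subset\PP^N$. Apply Proposition~\ref{prop:positive}(1) to $Y$ and $B$. Let $f_1,\dots,f_l\colon\PP^1\to Y$ be the resulting zeros, marked at $0$ and $\infty$, and let $m_j>0$ be the contribution of $f_j$ to $N(B)$. The pullback $P_j:=f_j^*X$ is a projective manifold. It is also a Hamiltonian fibration over $S^2$, whose fiber is the fiber $F$ of $\pi$. For $A\in H_2(X;\Z)$ with $\pi_*A=B$ and for $\alpha\in H^*(X)$, put
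\[
n_j(A,\alpha):=\sum_{S\mapsto A}\GW^{P_j}_{S,2}\bigl([pt],i_!(\alpha|_F)\bigr),
\]
where the sum is over the section classes of $P_j$ with image $A$.

\medskip
\noindent\textbf{Step 1.} We claim that
\begin{equation}\label{eq:lift}
\int_XJ_{A,d-1}\cup\alpha=\sum_{j=1}^lm_j\,n_j(A,\alpha).
\end{equation}
The morphism $\sigma$ in \eqref{eq:J} factors through $\Mb_{0,2}(Y,B)$. Impose the point condition and pull back the $d-1$ sections. This localizes the left hand side to the fibers $\sigma^{-1}(f_j)$. The fiber over $f_j$ is the space of stable maps to $P_j$ in the section classes $S\mapsto A$, with marked points lying over $0$ and $\infty$. It remains to compare the virtual classes.

Let $U\subset\Mb_{0,2}(Y,B)$ be the smooth open substack of free maps with irreducible domain. Let $\mathfrak U$ be the stack of prestable maps $f\colon C\to Y$ whose stabilization lies in $U$. For such maps $H^1(C,f^*TY)=0$, so $\mathfrak U$ is smooth of the expected dimension. Locally over $U$, it is the product of $U$ with the stack of degree one prestable maps to $\PP^1$ taking the marked points to $0$ and $\infty$. We use the exact sequence
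\[
0\to T_{X/Y}\to TX\to\pi^*TY\to0
\]
and the functoriality of virtual pullbacks~\cite{Man12}. They show that the virtual class of $\sigma^{-1}(U)$ is the virtual pullback of $[\mathfrak U]$, with respect to the relative obstruction theory given by the cohomology of $T_{X/Y}$ along the curve. Virtual pullback commutes with Gysin restriction to the point $f_j\in U$. The restricted class is the result of the same construction for $P_j\to\PP^1$. This proves \eqref{eq:lift}.

\medskip
\noindent\textbf{Step 2.} The number $n_j(A,\alpha)$ does not depend on $j$. Indeed, the $f_j$ have the same integral homology class and $Y$ is simply connected, so they are smoothly homotopic. Pull back $X$ along a homotopy. A K\"ahler form of $X$, plus a large multiple of the area form of $S^2$, is symplectic on every one of the resulting fibrations. Hence the $P_j$ are deformation equivalent, compatibly up to homotopy with their maps to $X$ and to $S^2$. The right hand side of \eqref{eq:lift} is therefore $N(B)\,n_1(A,\alpha)$, with $N(B)>0$.

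\medskip
\noindent\textbf{Step 3.} Suppose that $n_1(A,\alpha)=0$ for all $A$ and $\alpha$. Since $Y$ is simply connected, the restriction $H^*(X)\to H^*(F)$ is onto by Deligne's theorem~\cite{Del68}. The class $c$ of $P_1$ is the pullback of $c_1(T_{X/Y})$. The class $u$ is the pullback of the K\"ahler class of $X$, up to a multiple of the area class of $S^2$. So the monomial $q^{c(S)}t^{u(S)}$ depends only on the image of $S$ in $H_2(X;\Z)$. It follows that $\Psi([pt])=0$, which contradicts Theorem~\ref{thm:seidel}.

Thus $J_{A,d-1}\ne0$ for some $A$ with $\pi_*A=B$. This $A$ is a ruling class by Lemma~\ref{lem:recursion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X=X_m$, and let $K_j$ be the kernel of $H_2(X;\Q)\to H_2(X_j;\Q)$. Then $K_0=H_2(X;\Q)$ and $K_m=0$. Apply Proposition~\ref{prop:lift} to $X\to X_j$. By Lemma~\ref{lem:span}, the image of $V(X)$ in $H_2(X_j;\Q)$ contains the kernel of the map to $H_2(X_{j-1};\Q)$. This means that
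\[
K_{j-1}\subset V(X)+K_j\qquad\text{for }j=1,\dots,m.
\]
Hence $V(X)=H_2(X;\Q)$. The same equality holds for any K\"ahler manifold which is symplectic deformation equivalent to $X$. The theorem follows from Proposition~\ref{prop:obstruction}.
\end{proof}

\section{The Fujita invariant}\label{sec:fujita}

In this section $X\subset\PP^N$ is any projective manifold of dimension $n$, and $H=\mathcal O(1)$. Let $d(E)$ be the largest value of $c_1$ on a free class of degree at most $E$. We put $d(E)=0$ if there is no such class.

\begin{proposition}\label{prop:bend}
For every integer $E\geq1$,
\[
(E+1)\,a(X,H)\le d(E)+n+1.
\]
\end{proposition}

\begin{proof}
Write $d=d(E)$ and $W=W_E$, and take a rational number $0<t<a(X,H)$. By \cite[Theorem~0.2]{BDPP13}, the class $K_X+tH$ is negative on some covering family of curves. So there is a map $f\colon C\to X$ from a smooth projective curve of some genus $g$, with $f(C)\not\subset W$ and $c_1(C)>t\,H\cdot C$. It suffices to prove
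\begin{equation}\label{eq:bend}
(E+1)\,c_1(C)\le(d+n+1)\,H\cdot C.
\end{equation}

\noindent\textbf{Step 1. Reduction modulo $p$.}
For $\hat x$ in the cone over $X\setminus W$, let $Z(\hat x)$ be the set of coefficient vectors $(a_1,\dots,a_E)$ of the polynomials \eqref{eq:v} of stable maps of degree at most $E$. It is stable under the scaling $a_j\mapsto c^ja_j$, and $\dim Z(\hat x)\le d$ by Lemma~\ref{lem:dimension}.

Formula \eqref{eq:v} makes sense over any field. It exhibits the union of the sets $Z(\hat x)$ as the image of a scheme of finite type, which parametrizes $\hat f_0$, the $w_j$ and the trees. Spread out all these data over a finitely generated ring. Fiber dimension is constructible, so the bound $\dim Z(\hat x)\le d$ persists at a general closed point. We may therefore work over $k=\overline{\mathbb F}_p$.

\medskip
\noindent\textbf{Step 2. A curve of maps with prescribed jets.}
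Let $C'\to C$ be an iterated Frobenius morphism of degree $q>E$. The composition $C'\to X$ is given by a line bundle $\mathcal L$ of degree $q\,H\cdot C$ and a tuple $v^0\in H^0(C',\mathcal L)^{N+1}$. Let $T\subset H^0(C',\mathcal L)^{N+1}$ be the locally closed set of tuples which have no common zero and define maps to $X$. The space of maps $C'\to X$ has dimension at least $q\,c_1(C)+n(1-g)$ at our point \cite[II.1]{Kol96}. Fixing the line bundle imposes at most $g$ conditions, and scaling adds one parameter. Hence
\[
\dim_{v^0}T\geq q\,c_1(C)+(n+1)(1-g).
\]
Let $l$ be the largest integer for which $l(d+n+1)$ is strictly less than the right hand side. We take $q$ so large that $l\geq1$.

Choose distinct points $p_1,\dots,p_l\in C'$ mapping outside $W$. At each $p_i$, choose a local parameter $z_i$ and a trivialization of $\mathcal L$ pulled back from $C$. Then $v^0=\hat x_i+O(z_i^q)$ with $\hat x_i\neq0$. Since $\dim Z(\hat x_i)\le d$, there are $d$ weighted homogeneous polynomials $\varphi_{i,1},\dots,\varphi_{i,d}$ in $a_1,\dots,a_E$, of positive degree, with no common zero on $Z(\hat x_i)$. Expand $v\in T$ as $\sum a_jz_i^j$, and impose for every $i$ the conditions
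\begin{equation}\label{eq:conditions}
a_0=\hat x_i,\qquad\varphi_{i,1}(a_1,\dots,a_E)=\dots=\varphi_{i,d}(a_1,\dots,a_E)=0.
\end{equation}
The cone over $X$ is smooth of dimension $n+1$ at $\hat x_i$. So near $v^0$ these amount to $l(d+n+1)$ equations, and $v^0$ satisfies them. The solution set therefore contains a curve. This curve is quasi-affine, so it has a point $v$ over $K=k((s))$ whose coordinates are not all integral.

\medskip
\noindent\textbf{Step 3. A bubble of degree greater than $E$ at each $p_i$.}
Choose $\nu>0$ such that $s^\nu v$ is integral and has nonzero reduction $v'$. Fix $i$, and write $v=\hat x_i+\sum_{j\geq1}a_jz_i^j$. Let $|a_j|$ denote the maximum of the $s$-adic norms of the entries of $a_j$. These norms are bounded, and their maximum is $|s|^{-\nu}>1$. So $|a_j|^{1/j}$ has a maximum greater than $1$, attained at finitely many $j$. Let $b_i$ be the largest such $j$.

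After a finite extension of $K$, choose $c$ with $|c|=|a_{b_i}|^{-1/b_i}<1$. The series $\hat x_i+\sum a_jc^jw^j$ has integral coefficients. Its reduction $\bar v(w)$ is a polynomial of degree $b_i$.

We claim that $\bar v$ is the polynomial of a stable map of degree $b_i$. Let $R$ be the valuation ring, and blow up $C'\times\operatorname{Spec}R$ along the ideal $(c,z_i)$ at $p_i$. The exceptional line has coordinate $w=z_i/c$, and $v$ restricts on it to $\bar v$. The tuple $v$ defines a morphism to $X$ on the generic fiber. Apply stable reduction to its graph. This attaches a tree of rational curves at each common zero $w_j$ of the entries of $\bar v$. The degree of this tree is the number of zeros of a general linear combination of the entries of $v$ which specialize to $w_j$. By Weierstrass preparation, it is the order of vanishing of $\bar v$ at $w_j$. The exceptional line, marked at $0$ and $\infty$ and with these trees attached, is the required stable map.

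If $b_i\le E$, then the coefficients of $\bar v$ give a point of $Z(\hat x_i)$. By homogeneity they still satisfy \eqref{eq:conditions}, contrary to the choice of the $\varphi_{i,j}$. Hence $b_i\geq E+1$.

\medskip
\noindent\textbf{Step 4. Counting degrees.}
For $0\le j<b_i$ we have $|a_j|\le|c|^{-j}<|a_{b_i}|$. So $v'$ vanishes to order at least $b_i$ at $p_i$. Since $v'$ is a nonzero tuple of sections of $\mathcal L$,
\[
l(E+1)\le\sum_ib_i\le q\,H\cdot C.
\]
As $q\to\infty$, the ratio $l/q$ tends to $c_1(C)/(d+n+1)$. This gives \eqref{eq:bend}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fujita}]
Both sides scale in the same way with $H$, so we may assume that $H$ is very ample. Write $a=a(X,H)$.

Suppose that $N(A)\ne0$. Proposition~\ref{prop:positive}(2) gives a free class $A'\le A$ with $c_1(A')\geq c_1(A)$. Free curves cover $X$, so $(K_X+aH)\cdot A'\geq0$. Hence
\[
c_1(A)\le c_1(A')\le a\,H\cdot A'\le a\,H\cdot A,
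\]
and the supremum is at most $a$.

For the reverse inequality we may assume that $a>0$. Then $d(E)>0$ for large $E$ by Proposition~\ref{prop:bend}. Choose a free class $A$ of least degree with $c_1(A)\geq d(E)$. It has degree at most $E$ and is optimal by Example~\ref{ex:optimal}. So $N(A)>0$ by Proposition~\ref{prop:positive}(1), and
\[
\frac{c_1(A)}{H\cdot A}\geq\frac{d(E)}{E}\geq a-\frac{n+1}{E}.
\]
Letting $E\to\infty$ proves the formula.

Finally, $N(A)=\int_XJ_{A,c_1(A)-1}$, where $J$ is defined using the embedding given by $H$. By \eqref{eq:recursion}, this number is determined by the cohomology ring, $c_1(X)$, the class $[\omega]$ and the operators $Q_A$. All of these are preserved by symplectomorphisms.
\end{proof}

\section{Examples}\label{sec:examples}

We give examples showing the role of the hypotheses and of the two main steps. Some open questions are collected at the end.

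\begin{example}
Symplectic deformation equivalence cannot be replaced by diffeomorphism in Theorem~\ref{thm:main}. Let $S$ be a del Pezzo surface of degree one and let $S'$ be the Barlow surface. Then $S\times\PP^1$ and $S'\times\PP^1$ are diffeomorphic~\cite{Rua94}. The first is Fano. The second is not rationally connected, since $S'$ is of general type.
\end{example}

\begin{example}\label{ex:Hirzebruch}
Let $X$ be the Hirzebruch surface with a section $\Sigma$ of self-intersection $-k$, where $k\geq2$, and let $F$ be a fiber. A free class has the form $A=i(\Sigma+kF)+jF$ with $i,j\geq0$. If $i>0$, then $A-\Sigma$ is again free, and
\[
c_1(A-\Sigma)=c_1(A)+k-2\geq c_1(A).
\]
So the only optimal classes are the multiples of $F$. The second direction in $V(X)$ comes from Proposition~\ref{prop:lift}, applied to $X\to\PP^1$.
\end{example}

\begin{example}
For $\PP^n$ with the hyperplane class we have $a=n+1$ and $d(E)=(n+1)E$. So equality holds in Proposition~\ref{prop:bend} for every $E$.
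\end{example}

\begin{example}
Theorem~\ref{thm:fujita} gives a criterion for Conjecture~\ref{conj} which does not involve a tower. Let $X$ be rationally connected, so that $H^2(X;\Q)$ is spanned by divisors. Suppose that $D\in H^2(X;\Q)$ vanishes on $V(X)$. Every class with $N(A)\ne0$ is a ruling class, so $a(X,H+D)=a(X,H)$ whenever both classes are ample. Hence the conjecture holds for $X$ unless the function $a(X,\cdot)$ on the ample cone is constant along all lines in one fixed direction.
\end{example}

The following questions remain open.

\begin{Question}
Let $X\to\PP^1$ be a morphism of projective manifolds with rationally connected general fiber and with some singular fibers. Does $X$ have a ruling class of positive degree over $\PP^1$?
\end{Question}

\begin{Question}
Does every Fano manifold have a nonzero genus zero Gromov--Witten invariant with two point insertions?
\end{Question}

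\end{document}
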